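\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm,paper=a4paper]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Hc}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\Rc}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The Flux Phase Conjecture at Low Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The energy of free fermions on the square lattice depends on the magnetic flux through the plaquettes. Hasegawa, Lederer, Rice and Wiegmann conjectured that it is lowest when there is one flux quantum per particle, and Lieb proved this at half filling. We prove the conjecture, in the thermodynamic limit, at every sufficiently small density and at every density sufficiently close to complete filling. The competing fluxes are arbitrary: they need not be uniform, periodic or small. We also show that, at a fixed chemical potential near the bottom of the band, every minimizer carries the predicted flux up to sign, with a total square error of the order of the perimeter.
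\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The model}

This paper is about the magnetic field that minimizes the energy of a lattice Fermi gas. Let $\Lambda_n=\{1,\dots,n\}^2$, and give each oriented edge a phase $\theta_{xy}=-\theta_{yx}$. The hopping operator on $\ell^2(\Lambda_n)$ is
\begin{equation}
(T_\theta\psi)(x)=-\sum_{y\in\Lambda_n,\ |y-x|=1}e^{-i\theta_{xy}}\psi(y).
\end{equation}
The flux $\Phi_p\in(-\pi,\pi]$ through a plaquette $p$ is the counterclockwise sum of the phases around $p$, taken modulo $2\pi$. The fluxes can be prescribed freely, and they determine $T_\theta$ up to a gauge transformation \cite{LL}. The ground state energy $E_n(N,\theta)$ of $N$ fermions is the sum of the $N$ lowest eigenvalues of $T_\theta$.

When all fluxes equal $\phi$ and $N/n^2\to\nu\in(0,1)$, the ratio $E_n(N,\theta)/n^2$ has a limit, which we call $e(\nu,\phi)$. The \emph{flux phase conjecture} says that the best choice at density $\nu$ is the uniform flux $\phi=2\pi\nu$.

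\subsection{Earlier work}

For a single particle, zero flux is optimal by the diamagnetic inequality. Affleck and Marston \cite{AM} found that a flux can lower the energy of a half-filled band. The rule $\phi=2\pi\nu$ was proposed in 1989 by Hasegawa, Lederer, Rice and Wiegmann \cite{HLRW}, after a numerical comparison of uniform fluxes. Rammal and Bellissard \cite{RB} studied uniform fluxes by semiclassical expansions, and periodic fluxes were considered in \cite{BBR}.

The minimization over \emph{all} fluxes was formulated by Lieb and Loss \cite{L1,LL}. Lieb \cite{L2} solved it for $\nu=1/2$, and Macris and Nachtergaele \cite{MN} simplified his proof. Both arguments use reflection positivity together with a particle-hole transformation, which ties them to half filling. We know of no other density in $(0,1)$ at which the conjecture has been proved. Uniformity cannot be taken for granted: in the related Falicov--Kimball model the optimal flux is non-uniform at certain densities \cite{GMMU}.

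\subsection{Main results}

The first theorem identifies the minimal energy.

\begin{theorem}\label{thm:main}
There exists $\nu_0>0$ such that the following holds for every $\nu\in(0,\nu_0]\cup[1-\nu_0,1)$. If $N_n/n^2\to\nu$, then
\begin{equation}\label{eq:main}
\lim_{n\to\infty}\frac1{n^2}\min_\theta E_n(N_n,\theta)=e(\nu,2\pi\nu).
\end{equation}
If $N=\nu n^2$, then $E_n(N,\theta)\ge n^2e(\nu,2\pi\nu)$ for every $\theta$. Furthermore,
\begin{equation}\label{eq:exp}
e(\nu,2\pi\nu)=-4\nu+2\pi\nu^2-\frac{\pi^2}2\nu^3+o(\nu^3)\qquad(\nu\to0).
\end{equation}
\end{theorem}

The second theorem describes the minimizers at a fixed chemical potential $\mu$. We write $s_\pm=\max(\pm s,0)$.

\begin{theorem}\label{thm:flux}
There exist $\mu_0>-4$ and a continuous function $\phi(\mu)=\frac12(\mu+4)+O((\mu+4)^2)$ on $(-4,\mu_0]$ with the following properties.
\begin{enumerate}
\item The infinite system with uniform flux $\phi(\mu)$ and chemical potential $\mu$ has density $\phi(\mu)/2\pi$.
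\item For every $n$, every minimizer $\theta$ of $-\Tr(\mu-T_\theta)_+$ satisfies
$$\sum_p\big(|\Phi_p|-\phi(\mu)\big)^2\le C_\mu\,n .$$
\end{enumerate}
\end{theorem}

\begin{remark}~
\begin{itemize}
\item[(i)] Formula \eqref{eq:main} is exact at each fixed $\nu$. Thus no arrangement of defects, however sparse, improves on the energy density of the uniform flux.
\item[(ii)] Periodic boundary conditions change the energy by $O(n)$, so \eqref{eq:main} holds for them too.
\item[(iii)] The proof uses compactness and gives no numerical value for $\nu_0$. The conjecture remains open for $\nu_0<\nu<1-\nu_0$, $\nu\ne1/2$.
\end{itemize}
\end{remark}

\subsection{Selection of the flux by a lower order energy}

The plan of the proof has a parallel in the work of Fournais, Kachmar and Pan \cite{FKP} on the Landau--de\,Gennes functional, where the vector potential is also an unknown. There the dominant energy is minimized by a whole family of fields. Compactness forces a minimizer towards this family. On each small cell the field is then replaced, through the Poincar\'e gauge, by one with constant curl. The resulting reduced energies add up to a lower order term, which selects within the family.

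In our problem the dominant energy is that of the continuum Fermi gas. Among constant fields it is minimized by the zero field and by every field for which an integer number $J$ of Landau levels is filled. The lattice adds $-\frac{\pi^2}6(2+J^{-2})\nu^3$ to the energy, and this selects $J=1$.

Three further ingredients turn this comparison into an exact theorem. First, nothing in the energy penalizes rough fields, so smoothness has to come from minimality (Section~\ref{sec:reg}). Second, each cell in which the field is far from the family must cost a fixed amount of continuum energy (Proposition~\ref{prop:cont} and Lemma~\ref{lem:exc}). Third, where $J=1$, the errors must decay with the distance to the other cells, so that no error proportional to the volume remains (Lemma~\ref{lem:good}).

\section{Behavior of the optimal flux}\label{sec:reg}

Write $\mu=-4+2h^2$ with $0<h\le1$, and rescale the lattice to $h\Z^2$. The sample $h\Lambda_n$ lies in $[0,\ell]^2$, where $\ell=nh$. On the lattice, $\int$ means $h^2\sum$. This also fixes the scalar product, the function $\delta_x$, and the diagonal $K(x,x)=\langle\delta_x,K\delta_x\rangle$ of an operator. We set
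\begin{equation}
H_\theta=h^{-2}(4+T_\theta)\ge0,\qquad F(s)=(2-s)_+,\qquad \E(\theta)=-\Tr F(H_\theta),
\end{equation}
and call a minimizer of $\E$ \emph{optimal}. Difference quotients and the lattice Laplacian are denoted by $\nabla_h$ and $\Delta_h$. Constants $c,C$, and those implicit in $\lesssim$, do not depend on $h$, $n$ or $\theta$. Constants $c_h,C_h$ may depend on $h$.

The purpose of this section is to prove:

\begin{theorem}\label{thm:reg}
There exist $h_0,c>0$, $R_0\ge3$ and constants $C_\alpha$ such that, if $h\le h_0$ and $\theta$ is optimal, then
$$\rho(x):=\one(H_\theta\le2)(x,x)\ge c,\qquad |\nabla_h^\alpha(h^{-2}\Phi_p)|\le C_\alpha\quad\text{for all }\alpha,$$
at all sites and plaquettes at distance at least $R_0$ from the boundary of $[0,\ell]^2$.
\end{theorem}

\subsection{A variational inequality}

Fix an optimal $\theta$. Let $\psi_1,\psi_2,\dots$ be an orthonormal basis of eigenfunctions for the range of $\one(H_\theta\le2)$, extended by zero. Put $\Psi(x)=(\psi_1(x),\psi_2(x),\dots)\in\ell^2(\mathbb N)$. Then $\rho=|\Psi|^2$ and $H_\theta\Psi=\mathsf E\Psi$, with a constant matrix $0\le\mathsf E\le2$. The diamagnetic bound on the heat kernel gives
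\begin{equation}\label{eq:rhoup}
\rho(x)\le e^2e^{-H_\theta}(x,x)\le C.
\end{equation}
Let $\nabla_{xy}\Psi=h^{-1}(e^{-i\theta_{xy}}\Psi(y)-\Psi(x))$ and $\Gamma=\Psi\Psi^*$. At each site of the sample,
\begin{equation}\label{eq:Gamma}
\Delta_h\Gamma=\sum_{y\sim x}(\nabla_{xy}\Psi)(\nabla_{xy}\Psi)^*-\mathsf E\Gamma-\Gamma\mathsf E .
\end{equation}

We regard $\Psi$ as a map into the cone $X=\ell^2(\mathbb N)/U(1)$, with distance $d_X(u,v)=\min_t|u-e^{it}v|$. Define
$$\D_\theta(\Psi)=\sum_{\rm edges}h^2|\nabla_{xy}\Psi|^2,\qquad \D(\Psi)=\sum_{\rm edges}d_X(\Psi(x),\Psi(y))^2,$$
and let $\D(\Psi;U)$ be the second sum restricted to the edges with midpoint in $U$.

\begin{lemma}\label{lem:var}
If $\Psi':h\Z^2\to X$ agrees with $\Psi$ outside a set $U\subset h\Lambda_n$, then
$$\D_\theta(\Psi)\le\D(\Psi')+2\int_U\rho .$$
In particular, $h|\nabla_{xy}\Psi|=d_X(\Psi(x),\Psi(y))$ on every edge.
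\end{lemma}

\begin{proof}
Choose representatives of $\Psi'$, and phases $\theta'$ with $\D_{\theta'}(\Psi')=\D(\Psi')$. Let $\gamma=\sum_i|\psi_i'\rangle\langle\psi_i'|$. Its non-zero eigenvalues are those of $\int\Psi'\Psi'^*\le1+\int_U\Psi'\Psi'^*$. Hence $\Tr(\gamma-1)_+\le\int_U|\Psi'|^2$. Splitting $\gamma=\min(\gamma,1)+(\gamma-1)_+$ gives
$$2\int|\Psi'|^2-\D(\Psi')=\Tr\gamma(2-H_{\theta'})\le\Tr F(H_{\theta'})+2\int_U|\Psi'|^2 .$$
By optimality, $\Tr F(H_{\theta'})\le\Tr F(H_\theta)=2\int\rho-\D_\theta(\Psi)$. This proves the inequality. The last assertion is the case $U=\emptyset$.
\end{proof}

To interpolate between maps into $X$ we use a retraction known from phase retrieval \cite{BZ}. The map $\iota(u)=uu^*/|u|$ embeds $X$ into the self-adjoint Hilbert--Schmidt operators, and $d_X(u,v)\le\|\iota u-\iota v\|_{\rm HS}\le\sqrt2\,d_X(u,v)$. Let $\lambda_2(K)\ge0$ be the second max-min value of $K$. Then
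$$\pi(K)=(K-\lambda_2(K))_+$$
is a retraction onto $\iota(X)$. It is $2$-Lipschitz. Indeed, if $\lambda_2(K)\le\lambda_2(K')$, replacing $\lambda_2(K)$ by $\lambda_2(K')$ changes $\pi(K)$ by an operator of rank at most one and norm at most $\|K-K'\|$. Moreover $K\mapsto(K-\lambda)_+$ is $1$-Lipschitz in the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:holder}
There is $\alpha_0>0$ such that $d_X(\Psi(x),\Psi(y))\lesssim|x-y|^{\alpha_0}$ at distance at least $10$ from the boundary.
\end{lemma}

\begin{proof}
Testing the trace of \eqref{eq:Gamma} against a smooth cut-off shows that $\D(\Psi;\cdot)$ is locally bounded. Let $Q_r$ be concentric squares of side $r$, with $Ch\le r\le1$. Let $K$ be the mean of $\iota\Psi$ over $Q_{2r}\setminus Q_r$, and let $\chi$ go from $1$ to $0$ inside this annulus. Apply Lemma~\ref{lem:var} to $\pi(\chi K+(1-\chi)\iota\Psi)$. By Poincar\'e's inequality,
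$$\D(\Psi;Q_r)\le C\D(\Psi;Q_{2r}\setminus Q_r)+Cr^2 .$$
Adding $C\D(\Psi;Q_r)$ to both sides and iterating gives $\D(\Psi;Q_r)\lesssim r^{2\alpha_0}$. Morrey's lemma finishes the proof.
\end{proof}

\subsection{The density does not vanish}

A map into $X$ is of class $H^1$ if its composition with $\iota$ is. We denote by $|\partial_j\Psi|$ its speed in the metric $d_X$, and put $|\nabla\Psi|^2=|\partial_1\Psi|^2+|\partial_2\Psi|^2$. This does not depend on the orthonormal frame, because $X\setminus\{0\}$ is a Riemannian manifold and the derivatives vanish almost everywhere on $\{\Psi=0\}$.

For a linear target, the best constant in the next lemma would be $1$. The freedom to change the magnetic field improves it.

\begin{lemma}\label{lem:ext}
There is $c_1>0$ such that every $H^1$ loop $\Psi:\R/2\pi\Z\to X$ has an $H^1$ extension $\Psi'$ to the disc with
$$\int|\nabla\Psi'|^2\le(1-c_1)\sqrt{IT},\qquad I=\int_0^{2\pi}|\Psi|^2\,dt,\quad T=\int_0^{2\pi}|\partial_t\Psi|^2\,dt .$$
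\end{lemma}

\begin{proof}
We may assume $T>0$. Lift the loop horizontally on each arc where it does not vanish. This gives a curve $\psi$ in $\ell^2(\mathbb N)$ with $|\psi'|=|\partial_t\Psi|$ and $\psi(t+2\pi)=e^{2\pi ik_0}\psi(t)$ for some $k_0\in\R$. Write $\psi=(2\pi)^{-1/2}\sum_{k\in k_0+\Z}c_ke^{ikt}$, so that $I=\sum|c_k|^2$ and $T=\sum k^2|c_k|^2$.

Given real functions $f_k$ with $f_k(0)=1$, let $\Psi'(e^{-s+it})$ be the class of $(2\pi)^{-1/2}\sum f_k(s)c_ke^{ikt}$. For any real function $a$,
$$\int|\nabla\Psi'|^2\le\sum_k|c_k|^2E_k,\qquad E_k=\int_0^\infty\Big(f_k'^2+(k-a(s))^2f_k^2\Big)ds .$$
We give two choices of $(a,f_k)$, defined for all $k\in\R$, for which the mean $\bar E_k$ of the two energies satisfies
\begin{equation}\label{eq:Ek}
\bar E_k\le(1-c_1)\frac{k^2+1}2 .
\end{equation}
This suffices. Indeed, with $\kappa=\sqrt{T/I}$, the functions $\kappa a(\kappa s)$ and $f_{k/\kappa}(\kappa s)$ have mean energy at most $(1-c_1)(k^2+\kappa^2)/2\kappa$. Summing over $k$ gives $(1-c_1)\sqrt{IT}$, so one of the two choices works.

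Let $g=\one_{[0,\pi]}\sin s$ and $a=\pm2\varepsilon g$. For $\big||k|-1\big|\le\delta$ take $f_k=e^{-|k|s}(1\pm\varepsilon\,{\rm sgn}(k)\,g)$. Then
$$\bar E_k=|k|+\varepsilon^2\int_0^\pi e^{-2|k|s}\big(g'^2+(4-8|k|)g^2\big)\,ds+O(\varepsilon^4).$$
At $|k|=1$ the integral equals $-(1-e^{-2\pi})/8$. Fix $\delta$ so that it stays below $-1/10$. For the other $k$ take $f_k=e^{-|k|s}$. Then $\bar E_k\le|k|+4\pi\varepsilon^2$, whereas $\frac12(k^2+1)-|k|\ge c_\delta(k^2+1)$. A small $\varepsilon$ gives \eqref{eq:Ek} in both cases.
\end{proof}

\begin{lemma}\label{lem:rho}
If $h$ is small, then $\rho\ge c$ outside a boundary layer of fixed width.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of optimal configurations with $h\to0$ such that, after a translation, $\rho(0)\to0$ and the boundary recedes to infinity.

\emph{Step 1. The limit.} Take a dense sequence of points in $\R^2$. After a unitary map of $\ell^2(\mathbb N)$, the value of $\Psi$ at the site nearest to the $i$-th point lies in the span of the first $i$ basis vectors. By \eqref{eq:rhoup} and Lemma~\ref{lem:holder}, a subsequence converges locally uniformly to a H\"older map $\Psi_\infty:\R^2\to X$. Put $\rho_\infty=|\Psi_\infty|^2$. We may assume that the measures $\D(\Psi;\cdot)$ converge weakly to a measure $\omega$. Then $\Psi_\infty\in H^1_{\rm loc}$ and
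\begin{equation}\label{eq:lim1}
\omega\ge|\nabla\Psi_\infty|^2dx,\qquad \omega-2\rho_\infty\le\tfrac12\Delta\rho_\infty\le\omega .
\end{equation}
For the first bound, estimate $d_X(\Psi(x),\Psi(x+\varepsilon e_j))^2$ along a lattice line by the Cauchy--Schwarz inequality, pass to the limit, and use Fatou's lemma as $\varepsilon\to0$. The second bound comes from the trace of \eqref{eq:Gamma}.

If $\omega(\partial B_r)=0$ and $\Psi'\in H^1_{\rm loc}$ equals $\Psi_\infty$ outside the disc $B_r$, then
\begin{equation}\label{eq:lim2}
\omega(B_r)\le\int_{B_r}|\nabla\Psi'|^2+2\int_{B_r}\rho_\infty .
\end{equation}
To see this, restrict $\Psi'(\cdot+y)$ to the lattice. On average over $y\in[0,h]^2$, its lattice energy is at most the continuum energy of $\Psi'$. Join it to $\Psi$ in the annulus $\mathcal A=\{r+\delta\le|x|\le r+2\delta\}$ by linear interpolation followed by $\pi$. The two maps are uniformly close on $\mathcal A$, so for a suitable $y$ the junction costs at most $C\omega(\mathcal A)+o(1)$. Apply Lemma~\ref{lem:var}, and let $h\to0$ and then $\delta\to0$.

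\emph{Step 2. The zero set of $\rho_\infty$ is open.} We use Almgren's frequency function \cite{Al}. Center the discs at a zero and put $r=e^s\le\frac12$. Let $I(s)$ and $T(s)$ be the quantities of Lemma~\ref{lem:ext} for $\Psi_\infty$ on $\partial B_r$. By \eqref{eq:lim1},
$$-2\int_{B_r}\rho_\infty\le\tfrac12I'\le\omega(B_r).$$
The left inequality gives $I(s)\ge(1-r^2)\sup_{s'\le s}I(s')$, and therefore $\int_{B_r}\rho_\infty\le r^2I$.

Suppose that $\rho_\infty$ does not vanish identically near the center. Then $I>0$. By \eqref{eq:lim1} and the Cauchy--Schwarz inequality,
$$\tfrac12I''\ge\frac{I'^2}{4I}+T-2r^2I$$
as measures. Together with \eqref{eq:lim2} and Lemma~\ref{lem:ext}, this shows that $\mathcal N=I'/2I$ satisfies
$$\mathcal N'\ge\frac TI-\mathcal N^2-2r^2,\qquad -2r^2\le\mathcal N\le(1-c_1)\sqrt{T/I}+2r^2 .$$
Put $Z=\mathcal N+4r^2>0$. Where $\mathcal N\ge Cr^2$ with $C$ large, we have $T/I\ge(1+c_1)\mathcal N^2$. Elsewhere $\mathcal N^2+Z^2\lesssim r^4$. In both cases $Z'\ge cZ^2$ for $s\le s_0$, if $s_0$ is negative enough. Thus $Z(s)\le1/(c(s_0-s))$, and $\ln I(s)\ge-o(|s|)$ as $s\to-\infty$. This contradicts the H\"older bound $I\lesssim e^{2\alpha_0s}$.

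\emph{Step 3. Conclusion.} The zero set is open, closed and contains $0$. Hence $\rho\to0$ locally uniformly. Let $\chi$ be a smooth cut-off that vanishes on $B_{11}$ and equals $1$ outside $B_{12}$, and let $\gamma=\chi\one(H_\theta\le2)\chi$. The IMS formula gives $\Tr\gamma(2-H_\theta)=\Tr F(H_\theta)-o(1)$. Now set the phases in $B_{10}$ to zero, and add to $\gamma$ one state supported in $B_9$ with energy at most $1$. This lowers $\E$ by $1-o(1)$, contrary to optimality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reg}}

We use the interior estimates for $\Delta_h$, which are uniform in $h$ (see \cite{Th} for the discrete Schauder theory). For $r\ge2h$,
\begin{equation}\label{eq:grad}
|\nabla_hu(x)|\lesssim r^{-1}\osc_{B(x,r)}u+r\sup_{B(x,r)}|\Delta_hu| .
\end{equation}
For bounded $u$, a bound on $\Delta_hu$ in $L^\infty$, respectively $C^{k,1/2}$, gives an interior bound on $u$ in $C^{1,1/2}$, respectively $C^{k+2,1/2}$. Testing against unit vectors extends these estimates to Hilbert space valued functions.

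In the region where $c\le\rho\le C$, Lemma~\ref{lem:var} and \eqref{eq:Gamma} give $|\Delta_h\Gamma|\lesssim|\nabla_h\Gamma|^2+1$. Take a disc $B(x_0,1)$ in this region. Let $x$ maximize $(1-|x-x_0|)|\nabla_h\Gamma(x)|$, and put $G=|\nabla_h\Gamma(x)|$ and $r=\varepsilon/G$, with $\varepsilon$ small and fixed. Since $G\lesssim h^{\alpha_0-1}$, we have $r\ge2h$ for small $h$. If $2r>1-|x-x_0|$, the maximum is at most $2\varepsilon$. Otherwise \eqref{eq:grad} gives $G\lesssim(G/\varepsilon)^{1-\alpha_0}+\varepsilon G+1$, so $G\lesssim1$. Hence $\nabla_h\Gamma$ is bounded.

Let $v=\Psi(x_0)/|\Psi(x_0)|$. On a disc of fixed radius about $x_0$ we have $|\langle v,\Psi\rangle|\ge c$. Choose there the gauge with $\langle v,\Psi\rangle>0$. By Lemma~\ref{lem:var},
$$\Psi=\frac{\Gamma v}{\langle v,\Gamma v\rangle^{1/2}},\qquad \theta_{xy}=\arg\langle\Psi(x),\Psi(y)\rangle .$$
So $\theta_{xy}$ and $h\nabla_{xy}\Psi$ are smooth functions of $(\Gamma(x),\Gamma(y))$ that vanish on the diagonal. Consequently $\theta_{xy}/h$ and the right side of \eqref{eq:Gamma} are smooth functions, with uniform bounds, of the neighboring values of $\Gamma$ and $\nabla_h\Gamma$. Induction with the Schauder estimates bounds all difference quotients of $\Gamma$, and hence of $\theta/h$. Finally, $h^{-2}\Phi_p$ is the discrete curl of $\theta/h$. \qed

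\section{Preliminaries}

\subsection{Smooth fields and the Poincar\'e gauge}

We call a field $b\in C^\infty(\R^2;\R)$ \emph{admissible} if $\|\partial^\alpha b\|_\infty\le C_\alpha$ for a fixed family of constants. The estimates below are uniform over admissible fields, and each of them involves only finitely many $C_\alpha$.

A function $(b_p)$ on the plaquettes, with centers $x_p$, will be identified with the smooth field $\sum_pb_p\varphi((y-x_p)/h)$. Here
$$\widehat\varphi(\xi)=\zeta(\xi)\prod_{j=1}^2\frac{\xi_j/2}{\sin(\xi_j/2)},$$
where $\zeta\in C_c^\infty((-\frac{3\pi}2,\frac{3\pi}2)^2)$ is real and even, and its translates by $2\pi\Z^2$ sum to $1$. This field has mean $b_p$ on $p$, and the construction preserves constants. Its derivatives are controlled by the difference quotients of $(b_p)$, since $\xi_j/(e^{i\xi_j}-1)$ is smooth on the support of $\zeta$.

Let $\curl A=b$ and $\Pi=-i\nabla-A$. On $L^2(\R^2)$ we put
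$$H_b=\Pi_1^2+\Pi_2^2,\qquad W_c=\tfrac1{12}(\Pi_1^4+\Pi_2^4).$$
The operators $U_j=e^{ih\Pi_j}$ are shifts by $he_j$ with phases $\int_x^{x+he_j}A$, so they also act on $\ell^2(h\Z^2)$. There we put
$$K_j=h^{-2}(2-U_j-U_j^*),\qquad W=\tfrac1{12}(K_1^2+K_2^2),\qquad L_b^t=K_1+K_2+th^2W\quad(0\le t\le1).$$
Thus $L^0_b$ is the operator of our model on the whole lattice, with fluxes $\int_pb$. In $L_b^1$ the discretization error of order $h^2$ has been removed.

Let $\Hc_b$ stand for $H_b$ or $L_b^t$. Let $\|\cdot\|_m$ be the Sobolev norm of order $m$ built from $\Pi_j$, or from $\nabla_j=(U_j-1)/h$ on the lattice. We write $\tau$ for the trace per unit area, and
$$|u|_{x,M}=\sup_y\,(1+|x-y|)^{-M}\max_{|\alpha|\le10}|\partial^\alpha u(y)| .$$

\begin{lemma}\label{lem:loc}
Let $f\in C_c^\infty(\R)$ and $M\ge0$. The following hold uniformly in $h$, $t$, $x$ and admissible $b$.
\begin{enumerate}
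\item[(a)] The norms $\|u\|_{2m}$ and $\|(\Hc_b+1)^mu\|$ are equivalent, and $\sup|u|\lesssim\|u\|_2$.
\item[(b)] For $k=1,2,3$, the $k$-th derivative of $b\mapsto f(\Hc_b)(x,x)$ in the directions $u_1,\dots,u_k$ is $O(\prod_i|u_i|_{x,M})$. The same holds for $(Wf(L^t_b))(x,x)$.
\item[(c)] Let $L,L'$ be operators $h^{-2}(4+T)$ on subsets of $h\Z^2$, with arbitrary phases, that coincide on $B(x,d)$, $d\ge1$. Then $\|\one_{B(x,d/2)}(f(L)-f(L'))\|\lesssim d^{-M}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Poincar\'e gauge of a field $u$ at $x$ is
\begin{equation}\label{eq:gauge}
a(y)=(y-x)^\perp\int_0^1s\,u(x+s(y-x))\,ds .
\end{equation}

(a) Use \eqref{eq:gauge} for $b$ on each cell of unit size. There $\Hc_b$ differs from $\Hc_0$ by a first order operator with uniformly smooth coefficients; on the lattice this uses that $h\nabla_j$ is bounded. The symbol of $\Hc_0$ is comparable to that of $-\Delta$, or of $-\Delta_h$. The estimates therefore follow from the Fourier transform and a partition of unity.

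(b) The diagonal is gauge invariant, so we may use \eqref{eq:gauge} for each $u_i$. Then $|\partial^\alpha a_i(y)|\lesssim(1+|y-x|)^{M+1}|u_i|_{x,M}$ for $|\alpha|\le10$. The derivatives of $\Hc_b$ are operators of order at most one, multilinear in the $a_i$. Those of $W$ have order at most three.

Give the Sobolev spaces weights that are powers of $(1+|y-x|^2)^{1/2}$. Commuting one power at a time shows that $(\Hc_b-z)^{-1}$ gains two derivatives in each weighted space. For bounded $z$ its norm is at most a power of $1/{\rm dist}(z,[0,\infty))$. Write $f(s)=(s+1)^{-4}f_1(s)$ on $[0,\infty)$, express $f_1(\Hc_b)$ by the Helffer--Sj\"ostrand formula \cite{DS}, and differentiate the resolvents. The resulting operators map order $-2$ to order $6$, and lose a fixed power of the weight. By (a), $\delta_x$ is bounded in every weighted space of order $-2$. This proves (b).

(c) If $\chi$ varies smoothly on the scale $d$, then $\|(L+1)^{-1/2}[L,\chi]\|\lesssim1/d$ for any phases. Iterate the resolvent identity with nested cut-offs between $B(x,d/2)$ and $B(x,d)$, and use the Helffer--Sj\"ostrand formula again.
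\end{proof}

By (a), if $f$ is only bounded with compact support, then $f(\Hc_b)\delta_x$ and $f(L_b^t)W\delta_x$ are bounded in every norm $\|\cdot\|_m$. Also, $f(H_b)$ has a smooth kernel, and all derivatives of $y\mapsto f(H_b)(y,y)$ are bounded.

\subsection{Comparison with the continuum}

\begin{lemma}\label{lem:comp}
Let $f\in C_c^\infty(\R)$ and $x\in h\Z^2$. Put $\varepsilon=h^4$ if $t=1$, and $\varepsilon=h^2$ otherwise. Then
\begin{align*}
f(L_b^t)(x,x)&=f(H_b)(x,x)+O(\varepsilon),\\
(Wf(L_b^t))(x,x)&=(W_cf(H_b))(x,x)+O(h^2),\\
F(L_b^1)(x,x)&=F(H_b)(x,x)+O(h^4(1+|\ln h|)).
\end{align*}
Moreover, the spectrum of $L_b^t$ in $[0,4]$ lies within $O(h^2)$ of that of $H_b$.
\end{lemma}

\begin{proof}
Write $L=L_b^t$ and $H=H_b$, and let $\Rc$ be restriction to the lattice. In this proof a function is \emph{regular} if it is bounded in a sufficiently high norm $\|\cdot\|_m$. We need three facts.

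First, $\Rc$ commutes with $U_j$. Taylor's formula for $e^{is\Pi_j}$ thus gives $(L\Rc-\Rc H)u=O(\varepsilon)$ and $(W\Rc-\Rc W_c)u=O(h^2)$ for regular $u$, in any fixed Sobolev norm.

Second, $\langle\Rc u,\Rc v\rangle=\langle u,v\rangle+O(h^4)$ for regular $u,v$. This is Poisson summation for $\bar uv\in W^{4,1}$.

Third, every regular lattice function is $\Rc u$ for a regular $u$. To construct $u$, take a partition of unity $\sum\chi_i^2=1$ on the unit scale. Multiply by $\chi_i$, apply band-limited interpolation in the local gauge \eqref{eq:gauge}, multiply by $\chi_i$ again, and sum.

By the first fact and Duhamel's formula, $(e^{isL}\Rc-\Rc e^{isH})u=O(\min(1,\varepsilon|s|))$. Hence
\begin{equation}\label{eq:inter}
(f(L)\Rc-\Rc f(H))u=O(\varepsilon'),\qquad\varepsilon'=\int|\widehat f(s)|\min(1,\varepsilon|s|)\,ds .
\end{equation}
For smooth $f$ we have $\varepsilon'\lesssim\varepsilon$. For $f=F(|\cdot|)$ we have $\varepsilon'\lesssim\varepsilon(1+|\ln\varepsilon|)$.

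Take a real $\chi\in C_c^\infty$ with $\chi f=f$. For regular $u$, \eqref{eq:inter} and the second fact give
$$\langle\chi(L)\delta_x,\Rc u\rangle=(\chi(H)u)(x)+O(\varepsilon)=\langle\Rc\chi(H)\delta_x,\Rc u\rangle+O(\varepsilon).$$
By the third fact we may take $\Rc u=\bar f(L)\delta_x$. This yields
$$f(L)(x,x)=(f(L)\Rc\chi(H)\delta_x)(x)+O(\varepsilon)=f(H)(x,x)+O(\varepsilon+\varepsilon').$$
The choice $\Rc u=\bar f(L)W\delta_x$ gives the estimate with $W$.

Finally, let $s\le4$ be in the spectrum of $L$, and let $\Rc u$ be a unit vector in the range of $\one(|L-s|\le h^2)$. The first two facts give $\|u\|=1+O(h^4)$ and $\|(H-s)u\|=O(h^2)$.
\end{proof}

\subsection{The reduced energy of a uniform field}

With $D=\Pi_1+i\Pi_2$ we have
\begin{equation}\label{eq:susy}
H_-:=H_b-b=D^*D,\qquad H_+:=H_b+b=DD^* .
\end{equation}
These operators have the same non-zero spectrum, and $H_+\ge2\inf b$. So if $|b-1|\le\frac1{20}$, then $H_b$ has no spectrum in $(1.05,2.85)$. By Lemma~\ref{lem:comp}, for small $h$,
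\begin{equation}\label{eq:gap}
\|b-1\|_\infty\le\tfrac1{20}\quad\Longrightarrow\quad \Hc_b\text{ has no spectrum in }[1.2,2.8].
\end{equation}
We fix a real $f_0\in C_c^\infty(\R)$ that equals $F$ on $[0,\infty)\setminus[1.5,2.5]$.

For constant $b\neq0$, the $k$-th Landau level $(2k+1)|b|$ has density $|b|/2\pi$. The expectation of $\Pi_j^4$ in it is $\frac34b^2(2k^2+2k+1)$, as for a harmonic oscillator. Summing over $k<J$, we find for $|b|=1/J$
\begin{equation}\label{eq:gammaJ}
\one(H_b<2)(x,x)=\frac1{2\pi},\qquad \big(W_c\one(H_b<2)\big)(x,x)=\gamma_J:=\frac{2+J^{-2}}{48\pi}.
\end{equation}
The Fourier transform gives the same formulas for $b=0$, with $J=\infty$. In none of these cases is $2$ an eigenvalue.

For constants $\beta$ with $|\beta-1|\le\frac1{20}$, define
$$g_h(\beta)=F(L^0_\beta)(0,0)=f_0(L_\beta^0)(0,0).$$

\begin{lemma}\label{lem:unif}
For small $h$ we have $g_h''\le-c$. The maximum point $\beta_h$ of $g_h$ is continuous in $h$, and
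$$\beta_h=1+O(h^2),\qquad g_h(\beta_h)=\frac1{2\pi}+\gamma_1h^2+o(h^2).$$
Furthermore, $\one(L^0_\beta<2)(0,0)=\beta/2\pi$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:loc} and \ref{lem:comp}, $g_h$ is bounded in $C^3$ and converges to $g_0(\beta)=\beta(2-\beta)/2\pi$. It therefore converges in $C^2$. This gives the concavity. The maximum point is unique, hence continuous in $h$. Differentiating $\tau f_0(L_\beta^t)$ in $t$ gives
\begin{equation}\label{eq:path}
g_h(\beta)=f_0(L^1_\beta)(0,0)-h^2\int_0^1\big(Wf_0'(L_\beta^t)\big)(0,0)\,dt .
\end{equation}
The first term is $g_0(\beta)+O(h^4)$. The integral is uniformly Lipschitz in $\beta$, and tends to $-\gamma_1$ at $\beta=1$. Thus $g_h(\beta_h)\ge g_h(1)$ implies $(\beta_h-1)^2\lesssim h^2|\beta_h-1|+h^4$, and both expansions follow.

For the density we use gap labelling \cite{TKNN,Be}: if an energy stays in a spectral gap while the uniform flux $\phi$ runs through an interval, then the number of states per site below it is $r+s\phi/2\pi$, with fixed integers $r,s$. So the density is $rh^{-2}+s\beta/2\pi$. By Lemma~\ref{lem:comp} it is also $\beta/2\pi+O(h^2)$, uniformly in $\beta$. Hence $s=1$ and $r=0$.
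\end{proof}

\subsection{The second variation}

For a rapidly decreasing plaquette field $u$ put
$$\M_b(u)=\int\frac d{ds}f_0(L^0_{b+su})(x,x)\Big|_{s=0},$$
where the integral is over the sites $x$. By translation invariance, $\M_\beta(u)=g_h'(\beta)\int u$. For the same reason, the derivative of $\M_b(u)$ at $b=\beta$ in the direction $v$ equals $\int u\,(\sigma v)$, where $\sigma$ is a Fourier multiplier. Its symbol $\sigma(q)$ is the second derivative of $f_0(L^0_b)(0,0)$ at $\beta$ in the directions $e^{-iq\cdot x_p}$ and $e^{iq\cdot x_p}$. Let $\hat q^2$ be the symbol of $-\Delta_h$.

\begin{lemma}\label{lem:hess}
For small $h$ and $|\beta-1|\le\frac1{20}$,
$$|\partial^\alpha\sigma(q)|\le C_\alpha(1+\hat q^2)^{10},\qquad -\sigma(q)\ge c\,(1+\hat q^2)^{-1}.$$
\end{lemma}

\begin{proof}
The upper bounds follow from Lemma~\ref{lem:loc}(b). For the lower bound, note that $\sigma(q)$ is the sum of the second derivatives of $\tau f_0(L^0_{\beta+sv})$ at $s=0$ for $v=\cos q\cdot x$ and $v=\sin q\cdot x$. For $q\ne0$ these fields have bounded vector potentials $a$. Let $L',L''$ be the derivatives of the operator in such a gauge. Let $dP_\lambda$ be the spectral measure of $L=L^0_\beta$, and $P=\one(L<2)$. Since $f_0'=-1$ below the gap and $f'_0=0$ above it, each of the two contributions to $-\sigma(q)$ is
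\begin{equation}\label{eq:second}
\tau(PL'')-2\iint_{\lambda<2<\lambda'}\frac{\tau(dP_\lambda\,L'\,dP_{\lambda'}\,L')}{\lambda'-\lambda}.
\end{equation}

\emph{Step 1. Large $\hat q$.} Let $a$ be the rotated discrete gradient of $g=-v/\hat q^2$. The first terms in \eqref{eq:second} then add up to $(\beta/\pi+O(h^2))\hat q^{-2}$.

We have $\langle\phi,L'\psi\rangle=\int a\cdot\mathbf j$, with $\mathbf j_k=i(\bar\phi\,\nabla_k\psi-\overline{\nabla_k\phi}\,\psi)$. Summation by parts turns this into the integral of $g$ against the discrete curl of $\mathbf j$. In that curl, second differences occur only through $[\nabla_1,\nabla_2]$ and $h\nabla_j\nabla_k$. The operators $[\nabla_1,\nabla_2]$ and $h\nabla_j$ are bounded. So $L'$ is a finite sum of terms $B_1^*gB_2$, with $B_1,B_2$ of order at most one. By \eqref{eq:gap}, the double integral is at most
$$C\tau\big(|(L+1)^{-1/2}L'P|^2\big)\lesssim\sup|g|^2\le\hat q^{-4}.$$
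This proves the bound when $\hat q$ exceeds a fixed constant.

\emph{Step 2. Bounded $q$.} By Lemma~\ref{lem:comp} and the bound on third derivatives, $\sigma(q)$ converges locally uniformly to its continuum counterpart $\sigma_0(q)$. This is the well-known response of a filled Landau level (compare \cite{CWWH}), which we compute from \eqref{eq:second}.

By scaling and rotation take $\beta=1$ and $a=q^{-1}\sin(qx_1)e_2$, and put $\xi=q^2/2$. The matrix element of $e^{iqx_1}$ between the levels $0$ and $k$ has modulus $(\xi^ke^{-\xi}/k!)^{1/2}$. That of $\Pi_2e^{iqx_1}$ is, up to a phase, the $q$-derivative of this expression. Hence $\sigma_0=-K(\xi)/2\pi\xi$, where
$$K(\xi)=1-e^{-\xi}\sum_{k\ge1}\frac{\xi^{k-1}(k-\xi)^2}{k\cdot k!}=e^{-\xi}\Big(2\xi+\sum_{k\ge2}\frac{(k-1)\,\xi^{k+1}}{k\,(k+1)!}\Big).$$
For general $\beta$ the same formula holds with $\xi=|q|^2/2\beta$. Thus $-\sigma_0\ge e^{-\xi}/\pi$, and by continuity this includes $q=0$.
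\end{proof}

\subsection{The continuum energy}

For $\lambda\in[1,3]$ and $H_\pm$ as in \eqref{eq:susy}, let
$$Y_\pm=(\lambda-H_\pm)_+^{1/2}\,(\lambda-H_\mp)_-^{1/2}e^{-H_\mp}.$$
We need a semiclassical bound whose remainder controls these operators. For constant fields, the bound without remainder is due to Erd\H os, Loss and Vougalter \cite{ELV}.

\begin{prop}\label{prop:cont}
Let $b$ be admissible and $\ell\Z^2$-periodic, with flux per period in $2\pi\Z$. Then
$$S:=\frac{\lambda^2}{8\pi}-\tau\big((\lambda-H_b)_+\big)\ge c\,\tau\big(|Y_+|^4+|Y_-|^4\big).$$
\end{prop}

\begin{proof}
In the Bloch decomposition, $D$ becomes $D+z$, with $z=k_1+ik_2$, acting on a line bundle over the torus. The fibers have discrete spectrum, and $\tau=(2\pi)^{-2}\int\Tr\,dk$ over the Brillouin zone. In each fiber choose orthonormal eigenbases $H_+u_i=x_iu_i$ and $H_-v_j=y_jv_j$, and put $o_{ij}=\langle u_i,v_j\rangle$. Below, $\sum'$ means $(2\pi)^{-2}\int dk\sum_{i,j}$.

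\emph{Step 1. A sum rule.} We claim that, for Borel functions $f\ge0$,
\begin{equation}\label{eq:sum}
{\sum}'\,|o_{ij}|^2\int_0^1f\big(sx_i+(1-s)y_j\big)\,ds=\frac1{4\pi}\int_0^\infty f .
\end{equation}
The argument is of McKean--Singer type \cite{MS}. Let $G(t)=\int_0^t\tau(e^{-sH_-}e^{-(t-s)H_+})\,ds$. Since $\partial_{\bar z}H_+=D$ and $D^*e^{-sH_+}D=H_-e^{-sH_-}$,
$$\partial_{\bar z}\Tr(D^*e^{-tH_+})=\Tr e^{-tH_+}-\int_0^t\Tr\big(H_-e^{-sH_-}e^{-(t-s)H_+}\big)\,ds .$$
Integrate over $k$. The left side gives zero by periodicity, and the right side gives $G'(t)$. So $G$ is constant. The leading heat asymptotics give $G(0+)=1/4\pi$. This is \eqref{eq:sum} for $f(s)=e^{-ts}$, and the general case follows from uniqueness of the Laplace transform.

\emph{Step 2. Completing the square.} This step adapts an argument of Nussbaum and Szko\l a \cite{NS}. Put $\mathsf A=\lambda-H_+$ and $\mathsf B=\lambda-H_-$, with eigenvalues $\mathsf a_i$ and $\mathsf b_j$. Let $P=\one(H_b<\lambda)$, $Q=1-P$ and $p_{ij}=\langle u_i,Pv_j\rangle$. Since $P$ and $Q$ are projections,
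$$\Tr P\mathsf A=\sum_{i,j}\Big((\mathsf a_i)_+\big(|o_{ij}|^2-|o_{ij}-p_{ij}|^2\big)-(\mathsf a_i)_-|p_{ij}|^2\Big),$$
and likewise for $\mathsf B$. Set $s_{ij}=(\mathsf a_i)_++(\mathsf b_j)_+$ and $w_{ij}=|\mathsf a_i|+|\mathsf b_j|$. Let $Z$ have entries $Z_{ij}=p_{ij}-s_{ij}o_{ij}/w_{ij}$, with the convention $0/0=0$. Adding the two formulas gives
$$2\tau\big((\lambda-H_b)_+\big)={\sum}'\,\frac{s_{ij}^2}{w_{ij}}|o_{ij}|^2-{\sum}'\,w_{ij}|Z_{ij}|^2 .$$
Checking the possible signs of $\mathsf a_i$ and $\mathsf b_j$ shows that $s_{ij}^2/w_{ij}=2\int_0^1(s\mathsf a_i+(1-s)\mathsf b_j)_+\,ds$. By \eqref{eq:sum}, therefore,
$$2S={\sum}'\,w_{ij}|Z_{ij}|^2=\big\||\mathsf A|^{1/2}Z\big\|_{L^2(\tau)}^2+\big\|Z|\mathsf B|^{1/2}\big\|_{L^2(\tau)}^2 .$$

\emph{Step 3. The remainder.} We have
$$|\mathsf A|Z+Z|\mathsf B|=|\mathsf A|P+P|\mathsf B|-\mathsf A_+-\mathsf B_+ .$$
Multiply on both sides by $V=(H_b+1)^{-1/2}$. By Step 2 the result is $O(\sqrt S)$ in $L^2(\tau)$. Its diagonal blocks are $VP(\mathsf A_-+\mathsf B_-)PV$ and $-VQ(\mathsf A_++\mathsf B_+)QV$. It follows that $P\mathsf B_-^{1/2}$ and $\mathsf A_+^{1/2}QV$ are $O(S^{1/4})$ in $L^4(\tau)$. Now
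$$Y_+=\mathsf A_+^{1/2}\big(P\mathsf B_-^{1/2}\big)e^{-H_-}+\big(\mathsf A_+^{1/2}QV\big)V^{-1}\mathsf B_-^{1/2}e^{-H_-},$$
and the factors outside the parentheses are uniformly bounded. So $\tau(|Y_+|^4)\lesssim S$. The same argument applies to $Y_-$.
\end{proof}

The fields with vanishing remainder are those of \eqref{eq:gammaJ}.

\begin{lemma}\label{lem:rigid}
Let $b$ be admissible, not necessarily periodic, and let $\lambda=2$. Suppose that $Y_\pm=0$ and that $\one(H_b\le2)(x,x)>0$ for all $x$. Then $b$ is constant, and $|b|\in\{0,1,\frac12,\frac13,\dots\}$.
\end{lemma}

\begin{proof}
Let $\mathcal V_\pm$ be the closed span of the ranges of $\mathsf A_\pm$ and $\mathsf B_\pm$. The condition $Y_\pm=0$ says that $\mathcal V_+\perp\mathcal V_-$. Hence $\mathcal V_-$ reduces both $\mathsf A$ and $\mathsf B$. On $\mathcal V_-$ both are non-positive, with no common kernel. On $\mathcal V_-^\perp$ both are non-negative. As $\mathsf A+\mathsf B=2(2-H_b)$, the projection onto $\mathcal V_-^\perp$ is $P=\one(H_b\le2)$.

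Thus $P$ commutes with $\mathsf B-\mathsf A=2b$, that is, $(b(x)-b(y))P(x,y)=0$. The kernel is continuous and positive on the diagonal, so $b$ is constant. If $b\ne0$, then $H_\pm$ take the values $2k|b|$ and $2(k+1)|b|$ on the $k$-th Landau level. Since $Y_\pm=0$, the number $2$ never lies strictly between them. So $1/|b|$ is an integer.
\end{proof}

\section{Upper bound for the energy}

The uniform field provides the trial state.

\begin{prop}\label{prop:ub}
For small $h$ and all $n$, we have $\min_\theta\E(\theta)\le-\ell^2g_h(\beta_h)+C_h\ell$.
\end{prop}

\begin{proof}
Take the flux $h^2\beta_h$ in each plaquette. Let $\gamma$ be the compression of $\one(L^0_{\beta_h}<2)$ to the sample. Then $0\le\gamma\le1$, so $\E(\theta)\le-\Tr\gamma(2-H_\theta)$. This trace differs from $\ell^2g_h(\beta_h)$ only by the contribution of the $4n$ edges that leave the sample.
\end{proof}

\section{Lower bound for the energy}

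This section proves the matching bound.

\begin{theorem}\label{thm:lb}
For small $h$ and all $n$, every optimal $\theta$ satisfies
$$\E(\theta)\ge-\ell^2g_h(\beta_h)+c_h\sum_p\big(|\Phi_p|-h^2\beta_h\big)^2-C_h\ell ,$$
with $c_h>0$.
\end{theorem}

We fix an optimal $\theta$. After enlarging $C_h$, we may assume that $\ell$ is large in terms of $h$.

\subsection{Splitting into a continuum term and a lattice correction}

Multiply $h^{-2}\Phi_p$ by a smooth cut-off that vanishes within distance $R_0$ of the boundary and equals $1$ beyond distance $R_0+1$. Add a smooth bump in the boundary layer, of flux less than $2\pi$, so that the total flux lies in $2\pi\Z$. Extend periodically. By Theorem~\ref{thm:reg}, the resulting field $b$ is admissible. We have
\begin{equation}\label{eq:box}
-\E(\theta)\le\ell^2\,\tau F(L_b^0)+C\ell .
\end{equation}
Indeed, let $\chi$ remove a boundary layer of width $R_0+2$. By \eqref{eq:rhoup} and the IMS formula, $\chi\one(H_\theta\le2)\chi$ has energy $\E(\theta)+O(\ell)$. Its periodic repetition is, after a gauge transformation, a trial state for $L^0_b$.

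From now on $\lambda=2\beta_h=2+O(h^2)$, and $S$ and $Y_\pm$ are as in Proposition~\ref{prop:cont}. Take a real Schwartz function $\kappa$ with $\widehat\kappa$ supported in $(-\pi,\pi)^2$ and equal to $1$ near $0$. Its integer translates sum to $1$, and its higher moments vanish. For $x\in h\Z^2$ define
\begin{align*}
e_{\rm lat}(x)&=F(L_b^1)(x,x)+h^2\int_0^1{\rm Re}\,\big(W\one(L_b^t<2)\big)(x,x)\,dt,\\
e_{\rm con}(x)&=\int_{\R^2}\kappa(y)\,(\lambda-H_b)_+(x+hy,x+hy)\,dy,\\
w(x)&=e_{\rm lat}(x)-e_{\rm con}(x)-g_h(\beta_h)+\lambda^2/8\pi .
\end{align*}
The mean of $e_{\rm lat}$ over a period is $\tau F(L_b^0)$, by the Feynman--Hellmann formula in each Bloch fiber. The mean of $e_{\rm con}$ is $\tau((\lambda-H_b)_+)$. This gives the exact identity
\begin{equation}\label{eq:split}
\ell^2\,\tau F(L_b^0)=\ell^2g_h(\beta_h)-\ell^2S+\int_{h\Lambda_n}w .
\end{equation}
By Lemmas~\ref{lem:comp} and \ref{lem:unif}, uniformly as $h\to0$,
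\begin{multline}\label{eq:w}
h^{-2}w(x)=\int_0^1{\rm Re}\,\big(W\one(L_b^t<2)\big)(x,x)\,dt-\gamma_1\\
-h^{-2}\int_2^\lambda\Big(\one(H_b<s)(x,x)-\frac1{2\pi}\Big)ds+o(1).
\end{multline}
In particular, $|w|\lesssim h^2$ everywhere.

Divide $[0,\ell]^2$ into closed congruent square cells with side in $[1,2]$. Let $\eta\le\frac1{40}$ be a small constant, to be fixed in Lemma~\ref{lem:good}. We call a cell
\begin{itemize}
\item of \emph{type I} if its distance to the boundary is at least $R_0+2$, and $\big||b|-1\big|\le\eta$ on it;
\item of \emph{type II} if $|b|\le\frac34$ on it, and $w\le-h^2/300$ at all its sites;
\item \emph{exceptional} otherwise.
\end{itemize}
Let $N_{\rm II}$ and $N_{\rm ex}$ be the numbers of cells of the last two kinds. Since $b$ is continuous, a cell of type I never touches a cell of type II.

\subsection{The exceptional cells}

\begin{lemma}\label{lem:exc}
For fixed $\eta$ and small $h$, we have $N_{\rm ex}\le C\ell^2S+C_h\ell$.
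\end{lemma}

\begin{proof}
We claim that there are $R,\varepsilon>0$ with the following property for small $h$. If an exceptional cell has center $z$ at distance at least $1/h$ from the boundary, then $\max_\pm\|Y_\pm\one_{B(z,R)}\|\ge\varepsilon$.

Suppose not. Then there is a sequence of such cells with $h\to0$, $R\to\infty$ and $\|Y_\pm\one_{B(z,R)}\|\to0$. Translate so that $z$ stays bounded. Along a subsequence, $b\to b_\infty$ in $C^\infty_{\rm loc}$. In the gauge \eqref{eq:gauge} the operators $H_\pm$ converge on the core $C_c^\infty$, hence in the strong resolvent sense. So $Y_\pm$ converge strongly, and $Y_\pm=0$ for $b_\infty$ and $\lambda=2$.

Let $f\in C_c^\infty$ satisfy $f\ge\one_{[0,2]}$. Theorem~\ref{thm:reg} gives $f(H_\theta)(x,x)\ge c$. Lemma~\ref{lem:loc}(c), with $d=1/(2h)$, transfers this bound to $L^0_b$. Lemmas~\ref{lem:comp} and \ref{lem:loc}(b) then transfer it to $H_{b_\infty}$. Letting $f$ decrease to $\one_{[0,2]}$ gives $\one(H_{b_\infty}\le2)(x,x)\ge c$ for all $x$. By Lemma~\ref{lem:rigid}, $b_\infty$ is constant and $|b_\infty|=1/J$ for some $J\in\{1,2,\dots,\infty\}$.

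If $J=1$, the cell is eventually of type I. Suppose $J\ge2$. Replace the indicator functions in \eqref{eq:w} by a smooth cut-off that changes from $1$ to $0$ in a short interval around $2$. By the Cauchy--Schwarz inequality the error is at most $C\big(f(\Hc_b)(x,x)\big)^{1/2}$, where $f$ is a smooth bump over that interval. In the limit this is arbitrarily small, because $2$ is not an eigenvalue of $H_{b_\infty}$. For the smooth cut-off, Lemmas~\ref{lem:loc}(b) and \ref{lem:comp} allow us to replace $b$ by $b_\infty$ and the lattice by the continuum. By \eqref{eq:gammaJ}, uniformly on the cell,
$$h^{-2}w\to\gamma_J-\gamma_1\le-\frac1{64\pi}<-\frac1{300}.$$
So the cell is eventually of type II. Both cases are contradictory, and the claim follows.

For disjoint discs $B_i\subset[0,\ell]^2$,
$$\ell^2\tau(|Y_\pm|^4)=\|Y_\pm^*Y_\pm\one_{[0,\ell]^2}\|_{\rm HS}^2\ge\sum_i\|Y_\pm\one_{B_i}\|^4 .$$
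A fixed proportion of the discs $B(z,R)$ in the claim can be chosen disjoint. At most $C_h\ell$ cells lie too close to the boundary for the claim to apply. Proposition~\ref{prop:cont} now gives the result.
\end{proof}

\subsection{The cells of type I}

For a site $x$, let $d(x)$ be its distance to the union of the cells that are not of type I.

\begin{lemma}\label{lem:good}
If $\eta$ and $h$ are small and $d(x)\ge h^{-1/2}$, then
$$w(x)\le C\,d(x)^{-4},\qquad \sup_{B(x,1)}\big||b|-\beta_h\big|\le C\,d(x)^{-2}.$$
\end{lemma}

\begin{proof}
Translate $x$ to $0$ and put $d=d(x)$. By complex conjugation we may assume that $|b-1|\le\eta$ on $B_d=B(0,d)$. On this disc $H_\theta$ and $L_b^0$ coincide in a suitable gauge. As $h^{-1}\le d^2$, an error $O(d^{-\infty})$ absorbs every power of $h^{-1}$. Choose an admissible $\tilde b$ with $|\tilde b-1|\le\eta$ on $\R^2$ and $\tilde b=b$ on $B_{d-1}$.

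\emph{Step 1. Local changes of the flux.} Call a plaquette field $u$ a \emph{test field} if it is supported in $B_{d/5}$ and its difference quotients up to a sufficiently high fixed order are bounded. We claim that, if moreover $\|u\|_\infty\le\eta$ and $\int u\in2\pi\Z$, then
\begin{equation}\label{eq:test}
\int\big(f_0(L^0_{b+u})-f_0(L_b^0)\big)(y,y)\le O(d^{-\infty}).
\end{equation}

Since the total flux is a multiple of $2\pi$, we can add the fluxes $h^2u_p$ by changing phases in $B_{d/3}$ only. Let $H'=H_\theta+V$ be the resulting operator on the sample. Optimality gives $\Tr F(H')\le\Tr F(H_\theta)$. Interpolate the phases linearly and apply Lemma~\ref{lem:loc}(c) to $f_0'$ along the path. This shows that $\Tr f_0(H')-\Tr f_0(H_\theta)$ equals the left side of \eqref{eq:test}, up to $O(d^{-\infty})$. It remains to prove that
\begin{equation}\label{eq:G}
\Tr G(H')-\Tr G(H_\theta)=O(d^{-\infty}),\qquad G=(F-f_0)\one_{[1.5,2.5]} .
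\end{equation}

Let $E$ and $E'$ be the spectral projections of $H_\theta$ and $H'$ for $[1.3,2.7]$. Apply \eqref{eq:gap} to $\tilde b$ and $\tilde b+u$. By Lemma~\ref{lem:loc}(c), $VE$ and $VE'$ are $O(d^{-\infty})$ in trace norm. So
$$H''=H_\theta+(1-E)V(1-E)$$
is within $O(d^{-\infty})$ of $H'$ in trace norm. It commutes with $E$, and agrees with $H_\theta$ on the range of $E$.

Suppose that $H''\psi=s\psi$ with $\|\psi\|=1$, $E\psi=0$ and $s\in[1.5,2.5]$. Then each of $(H'-s)\psi$, $(1-E')\psi$, $V\psi$ and $(H_\theta-s)\psi$ is in turn $O(d^{-\infty})$. The last estimate contradicts $E\psi=0$. Hence $\Tr G(H'')=\Tr G(H_\theta)$. Since $G$ is Lipschitz, Lidskii's inequality gives \eqref{eq:G}.

\emph{Step 2. The first variation is almost constant.} By Lemma~\ref{lem:loc}(b), the left side of \eqref{eq:test} is $\M_b(u)+O(\int|u|_{y,20}^2)$. If $u$ is a test field with $\int u=0$, apply \eqref{eq:test} to $\pm d^{-M}u$ with $M$ arbitrarily large. This gives $\M_b(u)=O(d^{-\infty})$. Fix a test field $u_0$ with $\int u_0=1$, and put $m=\M_b(u_0)$. By linearity,
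\begin{equation}\label{eq:EL}
\M_b(u)=m\int u+O(d^{-\infty})\qquad\text{for all test fields }u.
\end{equation}
Next apply \eqref{eq:test} to a bump of flux $\pm2\pi$ and height $O(d^{-2})$. This gives $|m|\lesssim d^{-2}$. Since $g_h''\le-c$, there is a constant $\beta$ with
\begin{equation}\label{eq:beta}
g_h'(\beta)=m,\qquad|\beta-\beta_h|\lesssim d^{-2}.
\end{equation}
Thus $\M_b(u)-\M_\beta(u)=O(d^{-\infty})$ for all test fields.

\emph{Step 3. The field is almost constant.} Put
$$v=b-\beta,\qquad\tilde v=(1-\Delta_h)^{-k}v,\qquad\Omega(z)=\sup_p\,(1+|z-x_p|)^{-8}|\tilde v_p| ,$$
where $k$ is a large fixed integer. The operator $(1-\Delta_h)^{-k}$ is convolution with a probability measure having uniformly exponential tails. So $\tilde v$ is admissible, and $\Omega(z)\lesssim\eta+o(1)$ for $|z|\le d/10$, as $h\to0$. Interpolation on unit discs between $\tilde v$ and its high derivatives gives
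\begin{equation}\label{eq:interp}
|v|_{z,8}\lesssim\Omega(z)^{3/4}.
\end{equation}

For a plaquette center $z$ with $|z|\le d/10$, let $u_z=\sigma^{-1}(1-\Delta_h)^{-k}\delta_z$. By Lemma~\ref{lem:hess} we can choose $k$ so that $u_z$, and its difference quotients up to the order required of a test field, are $O((1+|y-z|)^{-22})$. Cutting $u_z$ off to a test field, we get $\M_b(u_z)-\M_\beta(u_z)=O(d^{-8})$. On the other hand, Taylor's formula and Lemma~\ref{lem:loc}(b) give
$$\M_b(u_z)-\M_\beta(u_z)=\tilde v(z)+O\Big(\int|u_z|_{y,20}\,|v|_{y,8}^2\Big)=\tilde v(z)+O\big(|v|_{z,8}^2\big).$$
With \eqref{eq:interp} this yields
$$|\tilde v(z)|\le C\big(\eta+o(1)\big)^{1/2}\,\Omega(z)+Cd^{-8}\qquad(|z|\le d/10).$$
We have $(1+|z|)^{-8}\Omega(z)\le\Omega(0)$, and the points with $|z|>d/10$ contribute $O(d^{-8})$ to $\Omega(0)$. Therefore
$$\Omega(0)\le C\big(\eta+o(1)\big)^{1/2}\,\Omega(0)+Cd^{-8}.$$
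The constant in the first term does not depend on $\eta$. We now fix $\eta$ so that this term can be absorbed. Then $\Omega(0)\lesssim d^{-8}$, and
\begin{equation}\label{eq:flat}
|b-\beta|_{0,8}\lesssim d^{-6}.
\end{equation}
Together with \eqref{eq:beta}, this proves the second assertion.

\emph{Step 4. The local energies.} Compare $b$ with $\tilde b$ by Lemma~\ref{lem:loc}(b), and use \eqref{eq:gap}. This gives $\one_{[1.3,2.7]}(\Hc_b)(y,y)=O(d^{-\infty})$ for $|y|\le d/2$. Up to such an error, we may replace $F$, $\one(\cdot<2)$ and $(\lambda-\cdot)_+$ in $e_{\rm lat}(0)$ and $e_{\rm con}(0)$ by the smooth functions $f_0$, $-f_0'$ and $f_0-(\lambda-2)f_0'$. By \eqref{eq:flat} we may then replace $b$ by $\beta$. Using \eqref{eq:path} and $\lambda=2\beta_h$, we obtain
\begin{align*}
e_{\rm lat}(0)&=g_h(\beta)+O(d^{-6})\le g_h(\beta_h)+O(d^{-6}),\\
e_{\rm con}(0)&=\frac{\beta(\lambda-\beta)}{2\pi}+O(d^{-6})=\frac{\lambda^2}{8\pi}-\frac{(\beta-\beta_h)^2}{2\pi}+O(d^{-6}).
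\end{align*}
By \eqref{eq:beta}, $w(0)\le Cd^{-4}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}

Let $x$ lie in a cell of type I. A nearest cell of another kind touches a cell of type I, so it is exceptional. Hence the sites of type I cells with $d(x)<h^{-1/2}$ cover an area $O(h^{-1}N_{\rm ex})$. On these sites, and on the exceptional cells, we use $|w|\lesssim h^2$. The remaining sites of type I cells satisfy
$$\int d(x)^{-4}\lesssim N_{\rm ex}\int_{|y|\ge h^{-1/2}}|y|^{-4}\,dy\lesssim hN_{\rm ex}.$$
Lemma~\ref{lem:good} and the definition of type II therefore give
$$\int_{h\Lambda_n}w\le ChN_{\rm ex}-ch^2N_{\rm II}.$$
By Lemma~\ref{lem:exc}, $\ell^2S\ge cN_{\rm ex}-C_h\ell$, with $c$ independent of $h$. For small $h$ this dominates $ChN_{\rm ex}$. From \eqref{eq:box} and \eqref{eq:split} we conclude that
$$\E(\theta)\ge-\ell^2g_h(\beta_h)+c\,(N_{\rm ex}+h^2N_{\rm II})-C_h\ell .$$
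The same division of the sites, with the second estimate of Lemma~\ref{lem:good}, gives
$$\sum_p\big(|\Phi_p|-h^2\beta_h\big)^2\le C_h(N_{\rm ex}+N_{\rm II}).$$
The theorem follows from these two inequalities. \qed

\section{Proof of the main theorems}

Fix $h_0$ so that all the preceding results hold for $h\le h_0$, and put $\mu_0=-4+2h_0^2$.

\subsection{Proof of Theorem~\ref{thm:flux}}

For $\mu=-4+2h^2$ let $\phi(\mu)=h^2\beta_h$. Its continuity, its expansion and the first assertion follow from Lemma~\ref{lem:unif}. Since $-\Tr(\mu-T_\theta)_+=h^2\E(\theta)$, the second assertion follows by comparing Theorem~\ref{thm:lb} with Proposition~\ref{prop:ub}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

The function $h\mapsto h^2\beta_h/2\pi$ is continuous and positive, and it tends to $0$ with $h$. So its range contains an interval $(0,\nu_0]$. Given $\nu$ in this interval, choose $h$ with $2\pi\nu=h^2\beta_h$, and let $\mu=-4+2h^2$. By Lemma~\ref{lem:unif}, the uniform system with flux $2\pi\nu$ has exactly $\nu$ states per site below $\mu$. Hence
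\begin{equation}\label{eq:legendre}
e(\nu,2\pi\nu)=\mu\nu-h^4g_h(\beta_h).
\end{equation}

Put $\mathcal P_n=\max_\theta\Tr(\mu-T_\theta)_+$. By Proposition~\ref{prop:ub} and Theorem~\ref{thm:lb}, $\mathcal P_n/n^2\to h^4g_h(\beta_h)$. Block diagonal trial states give $\mathcal P_{kn}\ge k^2\mathcal P_n$. Thus $\mathcal P_n\le n^2h^4g_h(\beta_h)$ for every $n$. For all $N$ and $\theta$ it follows that
$$E_n(N,\theta)\ge\mu N-\mathcal P_n\ge n^2e(\nu,2\pi\nu)+\mu(N-\nu n^2).$$
This is the finite volume inequality, and it gives the lower bound in \eqref{eq:main}. The uniform flux gives the upper bound.

By \eqref{eq:legendre} and Lemma~\ref{lem:unif}, with $h^2=2\pi\nu/\beta_h$ and $\gamma_1=1/16\pi$,
$$e(\nu,2\pi\nu)+4\nu=2\pi\nu^2\big(1-(1-\beta_h^{-1})^2\big)-\frac{h^6}{16\pi}+o(h^6)=2\pi\nu^2-\frac{\pi^2}2\nu^3+o(\nu^3).$$
This is \eqref{eq:exp}.

Finally, the lattice is bipartite, so the spectrum of $T_\theta$ is symmetric and $E_n(n^2-N,\theta)=E_n(N,\theta)$. The flux $2\pi(1-\nu)$ equals $-2\pi\nu$ modulo $2\pi$, and reversing all fluxes leaves the spectrum unchanged. This gives the theorem for $\nu\in[1-\nu_0,1)$. \qed

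\end{document}
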